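\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Thm}{Theorem}
\newtheorem*{conjecture}{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PC}{\mathbb{P}_{\mathbb{C}}}
\newcommand{\HC}{\mathbb{H}_{\mathbb{C}}}

\begin{document}

\title[A counterexample to Yue's gap conjecture]{A Counterexample to Yue's Gap Conjecture for Discrete Subgroups of $PU(1,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a convex cocompact subgroup of $PU(1,n)$ which is not a lattice. Yue conjectured that the critical exponent of $G$, which is the Hausdorff dimension of its limit set for the Carnot metric, is at most $2n-1$. We disprove this conjecture by constructing such a group in $PU(1,2)$ with critical exponent greater than $3$. The group can be taken to be free, so that its limit set is a Cantor set. We also show that for these groups the complement of the equicontinuity region in $\PC^2$ has positive Lebesgue measure.
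\end{abstract}

\maketitle

\section*{Introduction}

Let $\HC^n\subset \PC^n$ be the unit ball with its complex hyperbolic metric, normalized to have sectional curvatures in $[-4,-1]$, and let $G\subset PU(1,n)$ be a discrete group. The orbits of $G$ in the ball accumulate on the Chen--Greenberg limit set $\Lambda_{CG}(G)\subset\partial\HC^n$, see \cite{CG}. By the work of Navarrete \cite{Nav} for $n=2$, and of Cano and Seade \cite{CS} in general, this set governs the action on the whole of $\PC^n$: equicontinuity fails exactly along the complex hyperplanes that touch the sphere at a limit point.

A basic question is how large the limit set can be when it is not the whole sphere. If $G$ is convex cocompact, the Hausdorff dimension of $\Lambda_{CG}(G)$ for the Carnot metric is the critical exponent $\delta(G)$, while the sphere itself has dimension $2n$. In the other rank one geometries there are two opposite answers. In real hyperbolic $3$-space, Sullivan \cite{Sul} found convex cocompact groups of infinite covolume with exponent as close as one likes to that of a lattice. In quaternionic hyperbolic $n$-space, $n\geq2$, Corlette \cite{Cor} proved that no exponent lies strictly between $4n$ and the value $4n+2$ taken by lattices, and that there is a similar gap in the Cayley plane. In 1999 Yue \cite{Yue} proposed a complex hyperbolic version of Corlette's theorem, which we state as in \cite{DL}; see also \cite{Kap}.

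\begin{conjecture}[Yue]
If $G\subset PU(1,n)$ is convex cocompact, then either $G$ is a uniform lattice or $\delta(G)\leq 2n-1$.
\end{conjecture}

In this article we show that the conjecture is false. We prove:

\begin{Thm}\label{Thm:main}
There is a torsion-free convex cocompact group $G\subset PU(1,2)$ which is not a lattice and satisfies
$$\delta(G)\geq 3.01 .$$
It is the free product of a closed surface group and a free group. Furthermore, for every $\delta'<\delta(G)$ there is a finitely generated free subgroup $H\subset G$ which is convex cocompact and has $\delta(H)>\delta'$.
\end{Thm}

So the conjecture fails even for groups whose limit set is totally disconnected. This has a consequence for the action on the projective plane. For a convex cocompact Kleinian group in $PSL(2,\C)$ of infinite covolume, the equicontinuity region has full measure in $\PC^1$, by a theorem of Ahlfors \cite{Ahl}. In contrast one has:

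\begin{Thm}\label{Thm:eq}
There is a free convex cocompact group $H\subset PU(1,2)$ such that $\Lambda_{CG}(H)$ is a Cantor set of Euclidean Hausdorff dimension greater than $2$, and the complement in $\PC^2$ of the equicontinuity region of $H$ has positive Lebesgue measure.
\end{Thm}

The group $G$ comes from the following picture. Tessellate a complex line of $\HC^2$ by equilateral triangles, $19$ around each vertex. Through each vertex draw the orthogonal complex line, tessellate it in the same way, and continue. The vertices must be far enough apart for this tree of lines to be quasi-isometrically embedded, and a ping-pong argument across the Clifford torus shows that an edge length $\ell$ with $\cosh\ell>3$ is enough. They must also be close enough together for the tree to grow faster than $e^{3R}$. The number $19$, for which $\cosh \ell=3.0377\ldots$, meets both demands. The growth is estimated by means of a transfer operator, and the only numerical input is a table of nine distances.

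The closest earlier result is due to Dey and Liu \cite{DL}. Using ball quotients that fiber over curves, they produced, for $n=2,3$, finitely generated discrete groups with exponents smaller than $2n$ and tending to $2n$. Their groups are geometrically infinite and have the whole sphere as limit set, so, as they point out, Yue's conjecture was left open. Our tools have the following origins. Groups generated by Fuchsian groups acting on orthogonal complex lines are known as hybrids. They were proposed by Hunt and studied by Paupert \cite{Pau} and by Paupert and Wells \cite{PW}, in connection with lattices and thin groups. Our proof of discreteness is a form of Klein--Maskit combination \cite{Mas}. Bounding an exponent by applying a transfer operator to a positive test function is a standard method; compare \cite{McM, PV}. The passage to free subgroups uses the well-known fact that an infinite cyclic covering does not raise the bottom of the spectrum, which also underlies \cite{DL}.

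We do not decide whether Yue's inequality holds for some $n\geq 3$, nor whether there is a smaller gap for $n=2$. For free groups there is one, by a theorem of Bowen; see Remark \ref{r:bowen}.

\section{Preliminaries on complex hyperbolic geometry and critical exponents}

We work in an affine chart $\C^2\subset\PC^2$, with the Hermitian product $\langle z,x\rangle=z_1\overline{x}_1+z_2\overline{x}_2$. Then $\HC^2$ is the open unit ball, $\overline{\mathbb H}^2_\C$ is the closed one, and the distance $d$ is determined by its invariance under $PU(1,2)$ and by
$$\tanh d(0,z)=|z|,\qquad\text{that is,}\qquad \cosh d(0,z)=(1-|z|^2)^{-1/2}.$$
For $g\in PU(1,2)$ we write $\|g\|=d(0,g(0))$, so that $\|g^{-1}\|=\|g\|$ and $\|gh\|\leq\|g\|+\|h\|$. For $z\in\overline{\mathbb H}^2_\C$ we set
\begin{equation}\label{e:j}
j(g,z)=\frac{\sqrt{1-|x|^2}}{|1-\langle z,x\rangle|}\,,\qquad\text{where } x=g^{-1}(0).
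\end{equation}
One has
\begin{equation}\label{e:cocycle}
1-|g(z)|^2=j(g,z)^2\,(1-|z|^2),\qquad j(gh,z)=j(g,h(z))\,j(h,z).
\end{equation}
The first identity is \cite[Theorem 2.2.5]{Rud}. It implies the second one in the open ball, and then on the sphere by continuity.

We identify the unit disc $\D\subset\C$ with the complex line $\{z_2=0\}$ of $\HC^2$, which has curvature $-4$. The group $SU(1,1)$ embeds in $PU(1,2)$ as the group of transformations
$$
b(z_1,z_2)=\left(\frac{\alpha z_1+\beta}{\overline\beta z_1+\overline\alpha}\,,\ \frac{z_2}{\overline\beta z_1+\overline\alpha}\right),\qquad |\alpha|^2-|\beta|^2=1 .
$$
The first coordinate of $b(z)$ depends only on $z_1$, through the usual action on $\D$. If $w=b^{-1}(0)=-\beta/\alpha\in\D$, then $|\alpha|=(1-|w|^2)^{-1/2}$, and therefore
\begin{equation}\label{e:J}
j(b,z)=J(w,z_1),\qquad |b(z)_2|=J(w,z_1)\,|z_2|,
\end{equation}
where
$$J(w,x):=\frac{\sqrt{1-|w|^2}}{|1-\overline{w}x|}\,.$$
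We will also use the involution
$$\sigma(z_1,z_2)=(z_2,z_1).$$
It fixes $0$, exchanges $\D$ with the orthogonal line through $0$, and has $j(\sigma,\cdot)=1$.

\begin{definition}
Let $G\subset PU(1,2)$ be a discrete group. Its {\it limit set} $\Lambda_{CG}(G)$ is the set of accumulation points of the orbit of $0$. Its {\it critical exponent} is
$$\delta(G)=\inf\Big\{s>0:\ \sum_{g\in G}e^{-s\|g\|}<\infty\Big\}.$$
The group is {\it convex cocompact} if it acts cocompactly on some non-empty closed convex invariant subset of $\HC^2$. Its {\it equicontinuity region} $Eq(G)$ is the set of points of $\PC^2$ having a neighborhood on which $G$ is a normal family.
\end{definition}

It is standard that $G$ is convex cocompact if and only if it is finitely generated and the orbit map $g\mapsto g(0)$ is a quasi-isometric embedding for a word metric. In that case $\Lambda_{CG}(G)$ is homeomorphic to the Gromov boundary of $G$, and $G$ is a lattice only if $\HC^2/G$ is compact. See \cite{Bou, Kap}.

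The Carnot metric on $\partial\HC^2$ is bi-Lipschitz equivalent to the metric
$$\rho(\xi,\xi')=|1-\langle\xi,\xi'\rangle|^{1/2}.$$
We write $\dim_\rho$ for the corresponding Hausdorff dimension and $\dim_E$ for the Euclidean one. For a Riemannian manifold $M$, let $\lambda_0(M)$ be the infimum of the Rayleigh quotients $\int|\nabla u|^2/\int u^2$ of non-zero smooth functions with compact support. The next theorem is contained in \cite{Cor} and \cite{CI}.

\begin{theorem}\label{t:corlette}
Let $G\subset PU(1,2)$ be an infinite, torsion-free, convex cocompact group. Then:
\begin{enumerate}
\item $\dim_\rho\Lambda_{CG}(G)=\delta(G)$;
\item $\lambda_0(\HC^2/G)$ equals $4$ if $\delta(G)\leq2$, and $\delta(G)(4-\delta(G))$ if $\delta(G)\geq2$.
\end{enumerate}
\end{theorem}

Finally, we recall the case $n=2$ of \cite[Theorem 1]{CS}, which is needed only in Section \ref{s:eq}.

\begin{theorem}\label{t:cs}
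For a discrete group $G\subset PU(1,2)$, the set $\PC^2\setminus Eq(G)$ is the union of the complex projective lines tangent to $\partial\HC^2$ at the points of $\Lambda_{CG}(G)$.
\end{theorem}

\section{Trees of complex lines and convex cocompactness}\label{s:tree}

In this section we fix a number $\ell>0$ with
$$\cosh\ell>3,$$
and we say that $b\in SU(1,1)$ is {\it long} if $\|b\|\geq\ell$. Set
$$U=\{z\in\overline{\mathbb H}^2_\C:\ |z_1|^2\leq 1/2\}.$$
The sets $U$ and $\sigma(U)$ meet the sphere in the two solid tori bounded by the Clifford torus $|z_1|=|z_2|$.

\begin{lemma}\label{l:pingpong}
There is $\eta>0$ such that for every long element $b$ one has:
\begin{enumerate}
\item $\sigma b(U)\subset U$;
\item $j(\sigma b,z)\leq e^{-\eta\|b\|}$ for all $z\in U$.
\end{enumerate}
Consequently, if $b_1,\dots,b_m$ are long, then
\begin{equation}\label{e:growth}
\|b_1\sigma b_2\sigma\cdots\sigma b_m\|\geq\eta\,\big(\|b_1\|+\dots+\|b_m\|\big).
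\end{equation}
\end{lemma}

\begin{proof}
Define $r$ by $\tanh r=1/\sqrt2$. Then $\cosh2r=3$, so $\ell>2r$. Let $z\in U$ and $z'=b(z)$. In the disc $\D$ we have $d(b(0),z_1')=d(0,z_1)\leq r$, and hence
$$d(0,z'_1)\geq\|b\|-r>r .$$
Thus $|z_1'|^2>1/2$, which forces $|z_2'|^2<1/2$. This is (1).

Put $t=\|b\|$. By \eqref{e:J},
$$j(\sigma b,z)\leq e^{-\psi(t)},\qquad\text{where}\quad \psi(t)=\log\Big(\cosh t-\frac{\sinh t}{\sqrt2}\Big).$$
For $t>0$ the inequality $\psi(t)>0$ says that $2(\cosh t-1)^2>\cosh^2t-1$, that is, $\cosh t>3$. So $\psi(t)/t$ is continuous and positive on $[\ell,\infty)$. It tends to $1$ at infinity, and therefore has a positive lower bound $\eta$. This is (2).

Now let $h=(\sigma b_1)(\sigma b_2)\cdots(\sigma b_m)$ and apply its factors one at a time to $0\in U$. By (1) all the points obtained lie in $U$, so (2) and \eqref{e:cocycle} give
$$e^{-\|h\|}\leq\frac1{\cosh\|h\|}=j(h,0)\leq e^{-\eta(\|b_1\|+\dots+\|b_m\|)}.$$
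Since $\|\sigma h\|=\|h\|$, we get \eqref{e:growth}.
\end{proof}

Let us now construct the groups. We start from:
\begin{itemize}
\item a torsion-free cocompact lattice $S\subset SU(1,1)$, which is thus a closed surface group acting freely on $\D$;
\item an $S$-invariant set $V\subset\D$ containing $0$, whose points are at mutual distance at least $\ell$, and which consists of an even number $2q$ of $S$-orbits;
\item representatives $v_1=0,v_2,\dots,v_{2q}$ of these orbits, and elements $a_i\in SU(1,1)$ with $a_i(0)=v_i$ and $a_1=1$.
\end{itemize}
Let $i\mapsto i^*$ be the involution of $\{1,\dots,2q\}$ which exchanges $i$ and $i+q$ for $i\leq q$. Set
$$t_i=a_i\,\sigma\,a_{i^*}^{-1},\qquad\text{so that}\quad t_{i^*}=t_i^{-1}.$$
The transformation $t_i$ takes $v_{i^*}$ to $v_i$, and it takes $\D$ to the complex line orthogonal to $\D$ at $v_i$. We define
\begin{equation}\label{e:G}
G=\langle S,t_1,\dots,t_q\rangle\subset PU(1,2).
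\end{equation}

\begin{theorem}\label{t:cc}
The group $G$ is the free product of $S$ and a free group $F$ with basis $t_1,\dots,t_q$. It is discrete, torsion-free and convex cocompact, and it is not a lattice.
\end{theorem}

\begin{proof}
Consider the abstract free product $S*F$, with its natural homomorphism onto $G$. Each $g\in S*F$ has a unique normal form
\begin{equation}\label{e:normal}
g=s_0\,t_{i_1}\,s_1\,t_{i_2}\cdots t_{i_m}\,s_m,\qquad s_k\in S,\quad m\geq0,
\end{equation}
in which, for $0<k<m$, one never has both $s_k=1$ and $i_{k+1}=i_k^*$. The image of $g$ in $PU(1,2)$, still denoted $g$, equals $b_0\sigma b_1\sigma\cdots\sigma b_m$, where
$$
b_0=s_0a_{i_1},\qquad b_k=a_{i_k^*}^{-1}\,s_k\,a_{i_{k+1}}\quad(0<k<m),\qquad b_m=a_{i_m^*}^{-1}s_m,
$$
and $b_0=s_0$ if $m=0$. For $0<k<m$ the number $\|b_k\|$ is the distance between the points $v_{i_k^*}$ and $s_k(v_{i_{k+1}})$ of $V$. These points are distinct, because $S$ acts freely and \eqref{e:normal} is a normal form. So $b_k$ is long. Since $b_0(0)$ and $b_m^{-1}(0)$ lie in $V$, each of $b_0$ and $b_m$ either is long or fixes $0$. In the second case we may delete it, together with the adjacent $\sigma$, without changing $\|g\|$. Hence \eqref{e:growth} yields
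$$\|b_0\|+\dots+\|b_m\|\leq\eta^{-1}\|g\|,\qquad\text{and so}\qquad m\leq 1+(\eta\ell)^{-1}\|g\| .$$

Fix a finite generating set of $S$, and add the $t_i$ to it to generate $S*F$. We have $\|s_k\|\leq\|b_k\|+2\max_i\|a_i\|$, and $S$ acts cocompactly on $\D$. By the \v Svarc--Milnor lemma, the word length of $s_k$ is at most $C(\|b_k\|+1)$, with $C$ independent of $g$. Therefore the word length of $g$ is at most
$$m+C\sum_{k=0}^m(\|b_k\|+1)\leq C'(\|g\|+1),$$
for another constant $C'$. The orbit map of $S*F$ is also Lipschitz, so it is a quasi-isometric embedding. It follows that $G$ is discrete and that the kernel of $S*F\to G$ is finite. This kernel is trivial, since $S*F$ has no torsion. Thus $G\cong S*F$ is convex cocompact.

If $G$ were a lattice, $\HC^2/G$ would be a closed aspherical $4$-manifold. This is impossible, because $S*F$ has cohomological dimension $2$.
\end{proof}

\section{The dimension of the limit set}\label{s:dim}

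Here we choose $S$ and $V$ and prove Theorem \ref{Thm:main}. The key step is Lemma \ref{l:key}, a lower bound for the transfer operator with exponent $3$.

Consider the tessellation of $\D$ by equilateral triangles with angles $2\pi/19$. Place it so that $0$ is a vertex and one of its neighbors, $v$, is real and positive. Let $V$ be the set of vertices and $\ell$ the length of the edges. The metric $2d$ on $\D$ has curvature $-1$. So, by the usual formulas for right triangles, an isosceles triangle with legs of length $\ell$ and apex angle $\theta$ has a base of length $L$ and base angles $\varphi$ given by
\begin{equation}\label{e:trig}
\sinh L=\sinh(2\ell)\,\sin(\theta/2),\qquad\cot\varphi=\cosh(2\ell)\,\tan(\theta/2).
\end{equation}
Taking $\theta=2\pi/19$ and $L=\ell$ we obtain
$$\cosh\ell=\frac1{2\sin(\pi/19)}=3.03776\ldots>3 .$$
The Voronoi cells of $V$ are regular $19$-gons of inradius $\ell/2$, so distinct vertices are at distance at least $\ell$.

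Let $\Delta\subset SU(1,1)$ be the group of elements that preserve the tessellation. It is a cocompact lattice and it acts transitively on $V$. By Selberg's lemma it has a torsion-free subgroup $S$ of finite index. The tessellation descends to the closed surface $\D/S$, where each vertex has the odd valence $19$. Hence the number of $S$-orbits in $V$ is even. We choose all the $a_i$ in $\Delta$, and from now on $G$ is the resulting group \eqref{e:G}. Theorem \ref{t:cc} applies to it.

We will need only the vertices joined to $0$ by one or two edges. Put $\zeta=e^{2\pi \sqrt{-1}/19}$ and $c(w)=\cosh d(0,w)=(1-|w|^2)^{-1/2}$.

\begin{lemma}\label{l:table}
There is a finite set $W\subset V\setminus\{0\}$, invariant under multiplication by $\zeta$, such that $3<c(w)<17.4$ for all $w\in W$, and
$$\sum_{w\in W}c(w)^{-3}>0.92,\qquad\sum_{w\in W}c(w)^{-5}>0.075 .$$
\end{lemma}

\begin{proof}
For $1\leq k\leq9$, let $u_k$ and $\overline u_k$ be the two neighbors of $v$ for which the edge from $v$ makes an angle $2\pi k/19$ with the edge from $v$ to $0$. Let $W_k\subset V$ be the union of the orbits of $u_k$ and $\overline u_k$ under multiplication by $\zeta$. By \eqref{e:trig}, the function $c$ takes on $W_k$ the constant value
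$$c_k=\Big(1+\sinh^2(2\ell)\,\sin^2\frac{\pi k}{19}\Big)^{1/2},\qquad\text{where}\quad\sinh^2(2\ell)=303.71\ldots$$
These numbers increase strictly with $k$, starting from $c_1=\cosh\ell>3$. In particular the sets $W_k$ are disjoint.

The points $u_k$ and $\overline u_k$ have arguments $\pm\varphi_k$, where $\varphi_k$ is the base angle of the isosceles triangle $0,v,u_k$. We have $\varphi_1=2\pi/19$. Also $\varphi_2=\pi/19$, because the diagonal from $0$ to $u_2$ of the rhombus $0,v,u_2,u_1$ bisects its angle at $0$. By \eqref{e:trig} the angles $\varphi_k$ decrease strictly, so $0<2\varphi_k<2\pi/19$ for $k\geq3$, and then $u_k$ and $\overline u_k$ lie in different orbits. Thus the cardinality $n_k$ of $W_k$ is $19$ for $k=1,2$, and $38$ for $3\leq k\leq9$. The formula for $c_k$ gives the following bounds:
$$
\begin{array}{c|ccccccccc}
k&1&2&3&4&5&6&7&8&9\\ \hline
n_k&19&19&38&38&38&38&38&38&38\\
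c_k<&3.04&5.75&8.36&10.76&12.87&14.63&16.00&16.93&17.40\\
n_kc_k^{-3}>&.676&.099&.065&.030&.017&.012&.009&.007&.007
\end{array}
$$
Take $W=W_1\cup\dots\cup W_9$. The last row adds up to $0.922$, which gives the first inequality. For the second, the terms $k=1,2$ already contribute more than
$$\frac{0.676}{3.04^2}+\frac{0.099}{5.75^2}>0.076 .\qedhere$$
\end{proof}

The first sum in Lemma \ref{l:table} is less than $1$, so by itself it would not prove the theorem. We make up the difference by using the convexity of $|1-x|^{-3}$.

\begin{lemma}\label{l:average}
If $x\in\C$ and $|x|^2\leq1/2$, then
$$\frac1{19}\sum_{k=0}^{18}|1-\zeta^kx|^{-3}\geq1+\frac94|x|^2 .$$
\end{lemma}

\begin{proof}
Write $(1-x)^{-3/2}=\sum_{m\geq0}p_mx^m$, so that $p_0=1$, $p_1=3/2$ and $p_2=15/8$. The ratio $p_{m+1}/p_m=(2m+3)/(2m+2)$ decreases with $m$ and is at most $(m+2)/(m+1)$. Hence $p_{r+m}\leq p_rp_m$ and $p_m\leq m+1$. In particular $p_{r+19\nu}\leq 20^\nu p_r$.

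For $0\leq r\leq18$ let $P_r=\sum_{\nu\geq0}p_{r+19\nu}\,x^{r+19\nu}$. Then $(1-\zeta^kx)^{-3/2}=\sum_r\zeta^{kr}P_r$, so by Parseval's identity on $\Z/19\Z$ the average in the statement equals $\sum_r|P_r|^2$. Put $y=|x|^2$. We have $|P_r|\geq(1-\epsilon)\,p_r|x|^r$, where
$$\epsilon=\sum_{\nu\geq1}\big(20|x|^{19}\big)^\nu\leq21|x|^{19}\leq21\cdot2^{-15/2}\,y^2\leq y^2/8 .$$
Let $Q=1+\frac94y+\frac{225}{64}y^2$, which is less than $4$. Keeping the terms $r=0,1,2$ we get
$$\sum_r|P_r|^2\geq(1-2\epsilon)\,Q\geq Q-y^2\geq1+\frac94y .\qedhere$$
\end{proof}

\begin{lemma}\label{l:key}
Let $x\in\C$ with $y=|x|^2\leq1/2$. Then $J(w,x)\geq1/30$ for every $w\in W$, and
$$\sum_{w\in W}J(w,x)^3\Big(1+\frac74\,J(w,x)^2\,(1-y)\Big)\ \geq\ 1.05\,\Big(1+\frac74\,y\Big).$$
\end{lemma}

\begin{proof}
We have $J(w,x)=c(w)^{-1}|1-\overline wx|^{-1}$, and $17.4\,(1+1/\sqrt2)<30$. This gives the first claim.

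Since $c(w)>3$ we have $|w|^2>8/9$. So Lemma \ref{l:average}, applied to $\overline wx$, shows that the average of $|1-\overline wx|^{-3}$ over each $\zeta$-orbit in $W$ is at least $1+2y$. By Jensen's inequality, the average of $|1-\overline wx|^{-5}$ is at least $(1+2y)^{5/3}\geq1+2y$. As $c$ is constant on each orbit, Lemma \ref{l:table} gives
$$\sum_{w\in W}J(w,x)^3\geq0.92\,(1+2y),\qquad\sum_{w\in W}J(w,x)^5\geq0.075\,(1+2y).$$
Finally, $(1+2y)(1-y)\geq1$ for $0\leq y\leq1/2$. Hence the sum in the statement is at least
$$0.92\,(1+2y)+\frac74\cdot0.075=1.05125+1.84\,y\geq1.05\,\Big(1+\frac74\,y\Big).\qedhere$$
\end{proof}

Together with Theorem \ref{t:cc}, the next result gives the assertions of Theorem \ref{Thm:main} about $G$, and so disproves Yue's conjecture.

\begin{theorem}\label{t:delta}
The series $\sum_{g\in G}e^{-3.01\,\|g\|}$ diverges. Hence $\delta(G)\geq3.01$.
\end{theorem}

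\begin{proof}
We first attach an element of $G$ to each finite sequence $\mathbf w=(w_1,\dots,w_m)$ of points of $W$. Let $i_1=1$, and suppose that $i_k$ has been defined. The point $a_{i_k^*}(w_k)$ lies in $V$, because $a_{i_k^*}\in\Delta$. So there are a unique $s_k\in S$ and a unique index $i_{k+1}$ with
$$s_k(v_{i_{k+1}})=a_{i_k^*}(w_k).$$
In other words, the element $b_k=a_{i_k^*}^{-1}s_ka_{i_{k+1}}$ satisfies $b_k(0)=w_k$. It is long, and it depends only on $w_1,\dots,w_k$. Define
$$g_{\mathbf w}=t_{i_1}s_1t_{i_2}s_2\cdots s_mt_{i_{m+1}}\in G,\qquad h_{\mathbf w}=b_1\sigma\,b_2\sigma\cdots b_m\sigma .$$
Since $w_k\neq0$, we never have both $s_k=1$ and $i_{k+1}=i_k^*$. So $g_{\mathbf w}$ is written in normal form, and by Theorem \ref{t:cc} it determines $m$, the $s_k$ and the $i_k$. These determine $\mathbf w$. Thus the elements $g_{\mathbf w}$ are pairwise distinct. Moreover $g_{\mathbf w}=\sigma h_{\mathbf w}a_{i_{m+1}^*}^{-1}$, whence
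\begin{equation}\label{e:gh}
\|g_{\mathbf w}\|\leq\|h_{\mathbf w}\|+A,\qquad\text{where } A=\max_i\|a_i\| .
\end{equation}

Let $\xi=(0,1)\in U\cap\partial\HC^2$ and $f(z)=1+\frac74|z_1|^2$, and consider
$$Z_m=\sum_{\mathbf w\in W^m}j(h_{\mathbf w}^{-1},\xi)^3\,f\big(h_{\mathbf w}^{-1}(\xi)\big).$$
For the empty sequence we take $h_{\mathbf w}=1$, so $Z_0=1$. We claim that $Z_m\geq1.05\,Z_{m-1}$.

Fix $\mathbf w'\in W^{m-1}$ and put $z=h_{\mathbf w'}^{-1}(\xi)$. Since $h_{\mathbf w'}^{-1}=(\sigma b_{m-1}^{-1})\cdots(\sigma b_1^{-1})$, Lemma \ref{l:pingpong} shows that $z\in U$. So $y=|z_1|^2\leq1/2$, and $|z_2|^2=1-y$ because $z$ is on the sphere. For $\mathbf w=(\mathbf w',w)$ we have $h_{\mathbf w}^{-1}=\sigma b_m^{-1}h_{\mathbf w'}^{-1}$ with $b_m(0)=w$. Hence, by \eqref{e:cocycle} and \eqref{e:J},
\begin{align*}
j(h_{\mathbf w}^{-1},\xi)&=J(w,z_1)\,j(h_{\mathbf w'}^{-1},\xi),\\
f\big(h_{\mathbf w}^{-1}(\xi)\big)&=1+\tfrac74\,J(w,z_1)^2\,(1-y).
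\end{align*}
Summing over $w\in W$ with Lemma \ref{l:key}, and then over $\mathbf w'$, proves the claim.

Thus $Z_m\geq1.05^m$. The same lemma gives $j(h_{\mathbf w}^{-1},\xi)\geq30^{-m}$ for $\mathbf w\in W^m$. Since $f\leq2$ on $U$ and $1.05^{100}>30$, we obtain
\begin{equation}\label{e:level}
\sum_{\mathbf w\in W^m}j(h_{\mathbf w}^{-1},\xi)^{3.01}\geq\frac12\,\big(1.05\cdot30^{-1/100}\big)^m\geq\frac12 .
\end{equation}

It remains to compare these terms with distances. Let $m\geq1$ and $x=h_{\mathbf w}(0)$. The point $\sigma(x)=(\sigma b_1)\cdots(\sigma b_m)(0)$ lies in $U$ by Lemma \ref{l:pingpong}, so $|x_2|\leq1/\sqrt2$. By \eqref{e:j} and \eqref{e:gh},
$$j(h_{\mathbf w}^{-1},\xi)=\frac{\sqrt{1-|x|^2}}{|1-\overline x_2|}\leq\frac4{\cosh\|h_{\mathbf w}\|}\leq8\,e^{A}\,e^{-\|g_{\mathbf w}\|}.$$
So by \eqref{e:level}, for each $m\geq1$ the elements $g_{\mathbf w}$ with $\mathbf w\in W^m$ contribute at least $\frac12(8e^A)^{-3.01}$ to the series. As all the $g_{\mathbf w}$ are distinct, the series diverges.
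\end{proof}

We now turn to free subgroups. The following proposition is the last assertion of Theorem \ref{Thm:main}.

\begin{proposition}\label{p:free}
For every $\delta'<\delta(G)$ there is a finitely generated free subgroup $H\subset G$ which is convex cocompact and has $\delta(H)>\delta'$.
\end{proposition}

\begin{proof}
Let us first check that every finitely generated subgroup of $G$ is convex cocompact. By Klein combination \cite{Mas}, the group $S*F$ is isomorphic to a convex cocompact subgroup of $PSL(2,\C)$ with non-empty region of discontinuity. A theorem of Thurston \cite[Proposition 7.1]{Mor} says that the finitely generated subgroups of a geometrically finite Kleinian group with non-empty region of discontinuity are geometrically finite. Here there are no parabolic elements, so these subgroups are convex cocompact, and hence quasi-isometrically embedded in $S*F$. By Theorem \ref{t:cc}, their orbit maps in $\HC^2$ are quasi-isometric embeddings as well.

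Take a homomorphism $\phi:G\to\Z$ which is surjective on $S$ and trivial on $F$, and let $N$ be its kernel. Then $N$ meets each conjugate of $S$ in a subgroup of infinite index, and such a subgroup is free. By the Kurosh subgroup theorem, $N$ is free.

We may assume that $\delta'>2$. Put $\lambda=\delta'(4-\delta')<4$ and $M=\HC^2/G$. By Theorem \ref{t:corlette} we have $\lambda_0(M)<\lambda$, so some compactly supported smooth function $u$ on $M$ has Rayleigh quotient less than $\lambda$. Let $\widehat u$ be its lift to the infinite cyclic covering $\widehat M=\HC^2/N$. Integrating a closed $1$-form which represents $\phi$, we get a smooth function $\tau:\widehat M\to\R$ which increases by $1$ under a generator of the deck group. For each integer $R\geq1$ choose a smooth function $\chi_R:\R\to[0,1]$ which equals $1$ on $[0,R]$, vanishes outside $[-1,R+1]$ and has $|\chi_R'|\leq2$. The function $u_R=(\chi_R\circ\tau)\,\widehat u$ has compact support. Each set $\{k\leq\tau<k+1\}$ is a fundamental domain for the deck group, so as $R\to\infty$,
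$$\int_{\widehat M}u_R^2=R\int_Mu^2+O(1),\qquad\int_{\widehat M}|\nabla u_R|^2=R\int_M|\nabla u|^2+O(1).$$
Fix $R$ so large that $u_R$ has Rayleigh quotient less than $\lambda$.

Let $Y\subset\widehat M$ be a compact connected submanifold with boundary whose interior contains the support of $u_R$, and let $H$ be the image of $\pi_1(Y)$ in $N$. Then $H$ is finitely generated and free, and it is convex cocompact by the first paragraph. The inclusion of $Y$ lifts to an embedding of $Y$ in $\HC^2/H$ which is a local isometry. Hence $\lambda_0(\HC^2/H)<\lambda$. Since $\lambda_0(\HC^2)=4$, the group $H$ is non-trivial, and Theorem \ref{t:corlette} gives $\delta(H)>\delta'$.
\end{proof}

\begin{remark}\label{r:bowen}
Bowen \cite{Bow} proved that the Cheeger constants of the manifolds $\HC^2/H$, with $H$ discrete and free, have a uniform positive lower bound. By Cheeger's inequality and Theorem \ref{t:corlette}, the exponents of free convex cocompact groups are then bounded away from $4$. Together with Theorem \ref{Thm:main}, this shows that the supremum of these exponents lies strictly between $3$ and $4$.
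\end{remark}

\section{On the measure of the complement of the equicontinuity region}\label{s:eq}

By Theorem \ref{Thm:main} there is a free convex cocompact group $H$ with $\delta(H)>3$. It is not cyclic, so its Gromov boundary, and with it $\Lambda_{CG}(H)$, is a Cantor set. Theorem \ref{Thm:eq} therefore follows from the two results below. The first is a case of the comparison between Euclidean and Carnot dimensions in \cite{BRS}, and we include its short proof.

\begin{lemma}\label{l:euclid}
Let $H\subset PU(1,2)$ be torsion-free and convex cocompact, with $\delta(H)>3$. Then
$$\dim_E\Lambda_{CG}(H)\geq\delta(H)-1>2 .$$
\end{lemma}

\begin{proof}
On the sphere, a $\rho$-ball of small radius $r$ has volume comparable to $r^4$, see \cite[Proposition 5.1.4]{Rud}. A Euclidean ball of radius $r$ has volume comparable to $r^3$. Also $|\xi-\xi'|\leq\sqrt2\,\rho(\xi,\xi')$. In a Euclidean ball of radius $r$, take a maximal set of points at mutual $\rho$-distance at least $r$. The open $\rho$-balls of radius $r/2$ around them are disjoint and lie in the concentric Euclidean ball of radius $2r$, so there are at most $C/r$ of them. Thus every Euclidean ball of radius $r$ is covered by at most $C/r$ balls of $\rho$-radius $r$. This gives $\dim_\rho\leq\dim_E+1$ for all subsets of the sphere, and we conclude by Theorem \ref{t:corlette}.
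\end{proof}

The second follows Kaufman's Fourier-analytic proof of Marstrand's projection theorem. We refer to \cite{Mat} for the facts about energies that we use.

\begin{proposition}
Let $H\subset PU(1,2)$ be a discrete group with $\dim_E\Lambda_{CG}(H)>2$. Then $\PC^2\setminus Eq(H)$ has positive Lebesgue measure.
\end{proposition}

\begin{proof}
Write $\Lambda=\Lambda_{CG}(H)\subset\C^2=\R^4$. By Frostman's lemma, $\Lambda$ carries a probability measure $\mu$ with
$$\iint|\xi-\xi'|^{-2}\,d\mu(\xi)\,d\mu(\xi')<\infty .$$
In terms of the Fourier transform, this says that $\int_{\R^4}|\widehat\mu(x)|^2|x|^{-2}\,dx<\infty$.

For a unit vector $\omega\in\C^2$ let $\pi_\omega(\xi)=\langle\xi,\omega\rangle\in\C$, and let $\mu_\omega$ be the image of $\mu$ under $\pi_\omega$. Then $\widehat{\mu_\omega}(t)=\widehat\mu(t\omega)$ for $t\in\C$. Using polar coordinates in $\C$ and in $\R^4$,
\begin{align*}
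\int_{|\omega|=1}\int_\C|\widehat{\mu_\omega}(t)|^2\,dt\,d\omega
&=2\pi\int_{|\omega|=1}\int_0^\infty|\widehat\mu(r\omega)|^2\,r\,dr\,d\omega\\
&=2\pi\int_{\R^4}\frac{|\widehat\mu(x)|^2}{|x|^2}\,dx<\infty .
\end{align*}
So for almost every $\omega$ the probability measure $\mu_\omega$ has a square integrable density, and then $\pi_\omega(\Lambda)$ has positive area.

In our affine chart, the complex line tangent to the sphere at $\xi$ has equation $\langle z,\xi\rangle=1$. By Theorem \ref{t:cs}, the point $t\omega$ lies outside $Eq(H)$ whenever $t\neq0$ and $1/\overline t\in\pi_\omega(\Lambda)$. Hence the closed set $\PC^2\setminus Eq(H)$ meets almost every complex line through $0$ in a set of positive area. By Fubini's theorem it has positive measure.
\end{proof}

\end{document}
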